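\documentclass[10pt,centertags]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\eps}{\epsilon}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\g}{\mathfrak{g}}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\hd}{hd}
\DeclareMathOperator{\nc}{nc}
\DeclareMathOperator{\adim}{adim}
\DeclareMathOperator{\hl}{hl}
\DeclareMathOperator{\Rad}{Rad}
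\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\injrad}{injrad}
\DeclareMathOperator{\SO}{SO}

\begin{document}

\title{The cohomological dimension gap in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a simple Lie group of real rank $r\geq 2$ whose symmetric space has dimension $n$. We prove that a discrete, torsion-free subgroup of $G$ with cohomological dimension greater than $n-r$ is either a lattice or is contained in a proper parabolic subgroup. The bound is sharp. Nothing is assumed about finite generation, the injectivity radius, or unipotent elements. This proves the conjecture of Connell--McReynolds--Wang that a Zariski dense discrete subgroup of homological dimension greater than $n-r$ is a lattice. The thick part of the quotient manifold is treated with random flats, and the thin part with a complex of unipotent subgroups and totally geodesic subspaces. The two are joined by an arithmeticity criterion that extends the theorem of Oh and Benoist--Miquel on horospherical lattices.
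\end{abstract}

\maketitle

\section{Introduction}

In this paper, we determine how large the cohomological dimension of a discrete subgroup of a higher rank simple Lie group can be if the subgroup is not a lattice. Unless we say otherwise, $G$ is a connected, simple, real Lie group with trivial center and real rank $r\geq 2$, and $X=G/K$ is its symmetric space, of dimension $n$. A discrete, torsion-free subgroup $\Ga<G$ has an associated aspherical manifold $M=\Ga\backslash X$. The \textbf{cohomological dimension} of $\Ga$ is
\[ \cd(\Ga)=\sup\{k\,:\,H^k(\Ga;\E)\neq 0 \text{ for some $\Z\Ga$--module }\E\}. \]
The \textbf{homological dimension} $\hd(\Ga)$ is defined in the same way using homology, and $\hd(\Ga)\leq\cd(\Ga)$. We identify modules with flat bundles over $M$.

By Borel--Serre \cite{BorelSerre}, a torsion-free lattice of $\Q$--rank $q$ has dimension $n-q$, so the dimensions of lattices lie between $n-r$ and $n$. Our main theorem says that, apart from groups resembling cusps, only lattices have dimension above $n-r$.

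\subsection{The Dimension Gap}

Kapovich \cite{Kapovich} bounded the homological dimension of a Kleinian group, relative to its cusps, by the critical exponent plus one. Connell--Farb--McReynolds \cite{CFM} extended the method to the other rank one groups and found dimension gaps for subgroups without parabolics in $\mathrm{Sp}(m,1)$ and $\mathrm{F}_4^{-20}$. Connell--McReynolds--Wang \cite{CMW23} introduced the natural flow, which gives bounds of this kind in non-positive curvature. Fr\k{a}czyk--Lowe \cite{FL} and Connell--McReynolds--Wang \cite{CMW25} applied the flow in higher rank. For the classical groups, \cite{CMW25} proves $\hd(\Ga)<n-\alpha r$, with $\frac18\leq\alpha\leq\frac14$, for finitely generated Zariski dense non-lattices. That result assumes a condition on the growth indicator function and a lower bound on the injectivity radius. The same paper conjectures that $n-r$ is the true bound, with neither assumption.

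A \textbf{horospherical subgroup} is the unipotent radical of a proper parabolic subgroup. We call a connected unipotent subgroup $V<G$ \textbf{$\Ga$--rational} if $\Ga\cap V$ is a lattice in $V$.

\begin{theorem}[Dimension Gap]\label{thm:main}
If $\Ga<G$ is a discrete, torsion-free subgroup with $\cd(\Ga)>n-r$, then one of the following holds.
\begin{enumerate}
\item $\Ga$ is a lattice.
\item $\Ga$ lies in a proper parabolic subgroup, and it normalizes a $\Ga$--rational unipotent subgroup containing a horospherical subgroup.
\end{enumerate}
\end{theorem}

The second case does occur, since a cusp group of a lattice of $\Q$--rank one has dimension $n-1$. The bound is sharp. For $2\leq p<q$, a cocompact lattice in $\SO(p,q-1)<\SO(p,q)$ has dimension $p(q-1)=n-r$ and satisfies neither (1) nor (2).

The first consequence is \cite[Conj 1]{CMW25}, without its hypothesis of finite generation.

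\begin{corollary}[Connell--McReynolds--Wang Conjecture]\label{cor:conj}
Let $G$ be a connected, non-compact, simple Lie group with finite center and any real rank $r$. If $\Ga<G$ is discrete, torsion-free and Zariski dense with $\hd(\Ga)\geq n-r+1$, then $\Ga$ is a lattice.
\end{corollary}

In particular, every torsion-free thin group in $G$ has dimension at most $n-r$. In a torsion-free lattice of $\Q$--rank less than $r$, a Zariski dense subgroup therefore has finite index exactly when it has the same dimension as the lattice. The next corollary contains \cite[Conj 2]{CMW25}, which concerns subgroups of cocompact lattices.

\begin{corollary}[Homological Vanishing]\label{cor:nounip}
If $\Ga<G$ is discrete and torsion-free, has no nontrivial unipotent elements, and is not a cocompact lattice, then $\cd(\Ga)\leq n-r$.
\end{corollary}

\begin{corollary}[Topology of Infinite Volume Quotients]\label{cor:top}
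If $M=\Ga\backslash X$ has infinite volume and $\Ga$ fixes no point of $\partial_\infty X$, then $M$ is homotopy equivalent to a CW--complex of dimension at most $n-r$, and $H^j_c(M;\E)=0$ for every $j<r$ and every flat bundle $\E$. In particular, $M$ has one end.
\end{corollary}

These statements parallel the vanishing of cohomology below the rank for lattices. This was proved for unitary coefficients by Bader--Sauer \cite{BS}, and for $L^p$--coefficients by Bader--Bader--Bader--Sauer \cite{BBBS}, who deduced Farb's fixed point conjecture. We do not use those results.

\subsection{Random Flats}

Let $M_\eps=\{x\in M:\injrad(x)<\eps\}$ be the \textbf{$\eps$--thin part}. The relative vanishing theorem of \cite{CMW23} moves cycles into $M_\eps$ by contracting their volume. We work with the dual cycles, which have dimension less than $r$, and move them to infinity along randomly chosen Weyl cones. This gives the sharp range of degrees, and it applies to cohomology.

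\begin{theorem}[Relative Cohomological Vanishing]\label{thm:thick}
If $\Ga<G$ is discrete and torsion-free with infinite covolume, then the restriction $H^k(M;\E)\to H^k(M_\eps;\E)$ is injective for every $\eps>0$, every flat bundle $\E$, and every $k>n-r$.
\end{theorem}

Random flats were used by Leuzinger--Young \cite{LY} to fill spheres in arithmetic groups. Random cones in spherical buildings appear in work of Gromov \cite{Gromov} and Lubotzky--Meshulam--Mozes \cite{LMM}. We combine these ideas with the Lov\'asz local lemma, which lets us make infinitely many choices at once.

\subsection{The Thin Part}

It is remarked in \cite{CMW25} that removing the bound on the injectivity radius requires an understanding of the thin part of a general locally symmetric space. We control it by an invariant $\adim(\Sigma)$ of a discrete group $\Sigma$, its \textbf{algebraic dimension} (Definition \ref{def:adim}). It is the Hirsch length of the solvable radical plus the dimension of the symmetric space of the semisimple quotient.

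\begin{theorem}[Vanishing on the Thin Part]\label{thm:thin}
Let $\Ga<G$ be discrete and torsion-free. Suppose that $\adim(N_\Ga(V))\leq n-r$ for every nontrivial $\Ga$--rational unipotent subgroup $V$. Then the restriction $H^k(M;\E)\to H^k(M_\eps;\E)$ is zero for all small $\eps>0$, every flat bundle $\E$, and every $k>n-r$.
\end{theorem}

\subsection{Arithmeticity}

It remains to show that a Zariski dense group which violates the hypothesis of Theorem \ref{thm:thin} is a lattice. We rely on the following theorem, conjectured by Margulis, proved in most cases by Oh \cite{Oh98}, and completed by Benoist--Miquel.

\begin{theorem}[{\cite[Thm 2.16]{BM}}]\label{thm:BM}
If $\Ga<G$ is discrete and Zariski dense, and some horospherical subgroup is $\Ga$--rational, then $\Ga$ is a non-cocompact arithmetic lattice.
\end{theorem}

This does not apply directly. A normalizer of large dimension gives a rational unipotent group $V$ that \emph{contains} a horospherical subgroup $U$. But $U$ need not be characteristic in $V$, so it may lie irrationally with respect to $\Ga\cap V$. We overcome this with the following extension of Theorem \ref{thm:BM}. A horospherical subgroup is \textbf{reflexive} if it is conjugate to an opposite one.

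\begin{theorem}[Arithmeticity Criterion]\label{thm:arith}
Let $\Ga<G$ be discrete and Zariski dense. If some $\Ga$--rational unipotent subgroup contains a horospherical subgroup that is non-abelian or reflexive, then $\Ga$ is a non-cocompact arithmetic lattice.
\end{theorem}

The abelian case, as it arises in Theorem \ref{thm:main}, is handled by a separate argument with Galois conjugates. The use of closed orbits and generic conjugates in these proofs follows \cite{Oh98,BM}.

\subsection*{Outline of Paper.}
In \S\ref{sec:flats} we prove Theorem \ref{thm:thick}. In \S\ref{sec:adim} we define the algebraic dimension and describe the subgroups for which it exceeds $n-r$. In \S\ref{sec:thin} we prove Theorem \ref{thm:thin}. In \S\ref{sec:arith} we prove Theorem \ref{thm:arith}, and then Theorem \ref{thm:main} and its corollaries. A short appendix contains a Lie algebra computation used in \S\ref{sec:arith}.

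\section{Random flats}\label{sec:flats}

In this section $\Ga$ is discrete and torsion-free with infinite covolume. Let $o\in X$ be the point fixed by $K$ and let $\mf a^+$ be a closed Weyl chamber. The boundary $\partial_\infty X$ is a spherical building of dimension $r-1$. We write $\mc F$ for its compact space of chambers, and $\nu_x$ for the probability measure on $\mc F$ invariant under the stabilizer of $x\in X$.

For $c\in\mc F$ and $a\in\mf a^+$, let $x_{c,a}$ be the point at distance $|a|$ from $x$ on the ray to the point of $c$ of type $a/|a|$. Thus $x_{c,a}=gk\exp(a)o$ when $x=go$ and $c=gkc_0$, where $k\in K$ and $c_0$ is the standard chamber. Asymptotic rays do not diverge, and the measures $\nu_x$ have continuous relative densities. So there is $C_0$ such that
\begin{equation}\label{eq:compare}
d(x_{c,a},y_{c,a})\leq d(x,y),\qquad \nu_x\leq C_0\,\nu_y\ \text{ if } d(x,y)\leq 1.
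\end{equation}

\subsection{Weyl cones leave compact sets}

Since $G$ is simple of higher rank, there are $C,\kappa>0$ such that
\begin{equation}\label{eq:decay}
|\langle\pi(\exp a)v,w\rangle|\leq Ce^{-\kappa|a|}\|v\|\|w\|
\end{equation}
for all $K$--invariant vectors $v,w$ in any unitary representation $\pi$ of $G$ without invariant vectors \cite{Cowling,Oh02}. This applies to $L^2(\Ga\backslash G)$. Let $B_i\subset M$ be the open ball of radius $i$ about a base point, and let $\widetilde B_i\subset X$ be its preimage.

\begin{lemma}\label{lem:escape}
Given $0<\eps\leq1$ and $p>0$, there are numbers $t_1,t_2,\dots$ such that the open set
\[ E_x=\{c\in\mc F\,:\,x_{c,a}\in\widetilde B_i\text{ for some $i$ and some $a$ with }|a|\geq t_i\} \]
satisfies $\nu_x(E_x)\leq p$ whenever $x$ projects to $M\setminus M_\eps$.
\end{lemma}

\begin{proof}
Let $\mc A$ be a maximal $1$--separated subset of $\mf a^+$. The ball $B=B(x,\eps)$ embeds in $M$. By \eqref{eq:compare} and \eqref{eq:decay}, for each $a\in\mc A$ we have
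\begin{align*}
\nu_x\{c:x_{c,a}\in\widetilde B_{i+1}\}&\leq\frac{C_0}{\vol B}\int_B\nu_y\{c:y_{c,a}\in\widetilde B_{i+2}\}\,dy\\
&=\frac{C_0}{\vol B}\langle\pi(\exp a)1_{B_{i+2}},1_B\rangle\leq C_0C\Big(\frac{\vol B_{i+2}}{\vol B}\Big)^{1/2}e^{-\kappa|a|}.
\end{align*}
The series $\sum_{a\in\mc A}e^{-\kappa|a|}$ converges. Choose $t_i$ so that the sum of the right side over $a\in\mc A$ with $|a|\geq t_i-1$ is at most $2^{-i}p$. If $x_{c,a}\in\widetilde B_i$, then $x_{c,a'}\in\widetilde B_{i+1}$ for some $a'\in\mc A$ with $|a-a'|\leq1$. The lemma follows by summing over $i$.
\end{proof}

\subsection{Choosing the cones}

\begin{lemma}\label{lem:connected}
A finite union of apartments of $\partial_\infty X$ that all contain a chamber $c$ is $(r-2)$--connected.
\end{lemma}

\begin{proof}
Each apartment contains one antipode of the barycenter $\xi$ of $c$, and it is an interior point of a chamber. Tits geodesics of length less than $\pi$ are unique, so the complement of these antipodes in the union contracts to $\xi$ along geodesics. Any map of a sphere of dimension at most $r-2$ can be homotoped into the $(r-2)$--skeleton, which lies in that complement.
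\end{proof}

We use the Lov\'asz local lemma in the following form \cite[Cor 5.1.2]{AS}. Suppose finitely many events each have probability at most $1/(e(D+1))$, and each is independent of a collection consisting of all but at most $D$ of the others. Then with positive probability none of them occurs.

\begin{proposition}\label{prop:push}
Let $0<\eps\leq1$, and let $M$ be triangulated by simplices of diameter at most $\eps/10$. If $Q\subset M\setminus M_\eps$ is a subcomplex of dimension at most $r-1$, then its inclusion extends to a proper map $Q\times[0,\infty)\to M$.
\end{proposition}

\begin{proof}
Put $\rho=\eps/10$. Let $\mc V\subset X$ be the preimage of a maximal $\rho$--separated subset of $Q$. Let $\mc N$ be the complex whose simplices are the subsets of $\mc V$ with at most $r$ points and diameter at most $3\rho$. Each simplex meets at most $D=D(G,\eps)$ others. Nontrivial elements of $\Ga$ move points of $\mc V$ by at least $2\eps$. Hence $\Ga$ acts freely on the simplices, and distinct faces of one simplex lie in distinct orbits. Choose equivariantly a vertex $x_\sigma$ of each simplex $\sigma$.

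For one simplex $\sigma$ in each orbit, choose a chamber $c_\sigma$ at random with law $\nu_{x_\sigma}$, independently, and extend the choice equivariantly. Define finite sets of chambers $\mc C_\sigma$ by induction on dimension. For a vertex, $\mc C_\sigma=\{c_\sigma\}$. For any other simplex, $c_\sigma$ is almost surely opposite to every chamber $c\in\bigcup_{\tau\subsetneq\sigma}\mc C_\tau$, because it is independent of these chambers and the chambers not opposite to $c$ form a null set. Let $\mc C_\sigma$ consist of the chambers of the apartments spanned by these pairs $(c_\sigma,c)$.

The chambers of such an apartment are indexed by their Weyl distance from $c_\sigma$. So the members of $\mc C_\sigma$ can be listed as $\Phi_1,\dots,\Phi_N$, where $N$ is bounded in terms of $G$ and each $\Phi_j$ is an almost everywhere defined $G$--equivariant Borel function of $(c_\tau)_{\tau\subset\sigma}$. If all the $c_\tau$ had law $\nu_{x_\sigma}$, the law of $\Phi_j$ would be invariant under the stabilizer of $x_\sigma$, so it would equal $\nu_{x_\sigma}$. By \eqref{eq:compare}, the actual law of $\Phi_j$ is at most $C_0^{2^r}\nu_{x_\sigma}$.

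Call $\sigma$ \emph{good} if $\mc C_\sigma$ is defined and disjoint from the set $E_{x_\sigma}$ of Lemma \ref{lem:escape}. This fails with probability at most $NC_0^{2^r}p$. Choose $p$ so that this is less than $1/(e(D+1))$. By inner regularity, the event that $\sigma$ is good contains a compact event, depending only on $(c_\tau)_{\tau\subset\sigma}$, whose complement still has probability less than $1/(e(D+1))$. By the local lemma, any finitely many of these compact events occur together. By Tychonoff's theorem, there is a choice of chambers for which every simplex is good. Fix such a choice.

Let $|\mc C_\sigma|$ be the union of the closed chambers in $\mc C_\sigma$. We have $|\mc C_\tau|\subset|\mc C_\sigma|$ for $\tau\subset\sigma$. Since $\dim\mc N\leq r-1$, Lemma \ref{lem:connected} allows us to construct, skeleton by skeleton, a continuous equivariant map $\Omega\colon\mc N\to\partial_\infty X$ with $\Omega(\sigma)\subset|\mc C_\sigma|$.

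Let $\widetilde Q\subset X$ be the preimage of $Q$. Sending each vertex equivariantly to a point of $\mc V$ within distance $\rho$ defines a simplicial map $\lambda\colon\widetilde Q\to\mc N$. Let $\Psi(z,t)$ be the point at distance $t$ from $z$ on the ray to $\Omega(\lambda(z))$. This map is equivariant, so it descends to $Q\times[0,\infty)\to M$.

If $\sigma$ is the image of a simplex containing $z$, then $\Psi(z,t)$ is within distance $1$ of $(x_\sigma)_{c,a}$ for some $c\in\mc C_\sigma$ and some $a$ with $|a|=t$. As $\sigma$ is good, $\Psi(z,t)\in\widetilde B_{i-1}$ forces $t<t_i$, and then $z$ is within distance $t_i$ of $\widetilde B_{i-1}$. So the map is proper.
\end{proof}

\subsection{Proof of Theorem \ref{thm:thick}}

\begin{proof}
We may assume $\eps\leq1$. Triangulate $M$ by simplices of diameter at most $\eps/20$, and let $A$ be the union of the closed simplices meeting $M\setminus M_\eps$. Then $M\setminus A\subset M_\eps$, and $A$ is disjoint from $M_{\eps/2}$.

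Suppose $\alpha\in H^k(M;\E)$ vanishes on $M_\eps$. Then it comes from $H^k(M,M\setminus A;\E)$, which by Poincar\'e duality is the locally finite homology group $H^{\rm lf}_{n-k}(A;\E)$. As $n-k\leq r-1$, the dual of $\alpha$ is represented by a locally finite cycle in the $(r-1)$--skeleton $Q$ of $A$. The product of this cycle with $[0,\infty)$, pushed forward by the proper map of Proposition \ref{prop:push}, is a locally finite chain bounding it. Hence $\alpha=0$.
\end{proof}

\section{Algebraic dimension}\label{sec:adim}

We give $G$ the real Zariski topology coming from the adjoint representation, and write $\overline\Sigma$ for the Zariski closure of a subgroup $\Sigma$. The solvable and unipotent radicals of an algebraic group $H$ are $\Rad(H)$ and $R_u(H)$. Unipotent subgroups are always connected, and Lie algebras are denoted by the corresponding German letters.

\subsection{Rational subgroups}

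We recall some facts from \cite[Ch II]{Rag}. A discrete subgroup $\Lambda$ of a unipotent group $V$ is a lattice if and only if it is cocompact, if and only if it is Zariski dense. In that case $\log\Lambda$ contains an additive lattice of $\mf v$ and spans a $\Q$--form $\mf v_\Q$. The rational subgroups of $V$ correspond to the subalgebras defined over $\Q$.

For a discrete subgroup $\Sigma<G$, let $V_\Sigma$ be the Zariski closure of $\Sigma\cap R_u(\overline\Sigma)$. It is the largest $\Sigma$--rational unipotent subgroup normalized by $\Sigma$.

\begin{lemma}\label{lem:rational}
Let $\Sigma<G$ be discrete, let $H=\overline\Sigma$, and let $V,Z$ be $\Sigma$--rational unipotent subgroups.
\begin{enumerate}
\item $V\cap Z$ and $V\cap N_G(Z)$ are $\Sigma$--rational.
\item The image of $\Sigma$ in $H/\Rad(H)$ is discrete.
\item $V\cap R_u(H)$ is $\Sigma$--rational, and hence lies in $V_\Sigma$.
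\end{enumerate}
\end{lemma}

\begin{proof}
Suppose $F$ is an algebraic subgroup and the $\Sigma$--orbit of the base point in $G/F$ is closed and discrete. Then $(\Sigma\cap V)(V\cap F)$ is closed in $V$. So $V\cap F$ has a closed orbit in the compact space $(\Sigma\cap V)\backslash V$, and $V\cap F$ is rational. This applies to $F=Z$.

Next choose an additive lattice $\mc L\subset\mf z$ with $\exp\mc L\subset\Sigma$, and let $p$ be the wedge product of a basis of $\mc L$. The lattices $\Ad(\ga)\mc L$, $\ga\in\Sigma$, lie in the set of nilpotent $x\in\g$ with $\exp x\in\Sigma$, which is closed and discrete. By Minkowski's theorem, those of bounded covolume have bounded bases, so there are finitely many of them. Hence $\Sigma p$ is closed and discrete. The stabilizer of $p$ in $V$ is $V\cap N_G(Z)$, which proves (1).

By Auslander's theorem \cite[Thm 8.24]{Rag}, the closure of the image of $\Sigma$ in $H/\Rad(H)$ has solvable identity component. Its Lie algebra is normalized by a Zariski dense subgroup, so it is a solvable ideal of a semisimple algebra, and is zero. This proves (2). For (3), take $F=\Rad(H)$ in the first paragraph and note that $V\cap\Rad(H)=V\cap R_u(H)$.
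\end{proof}

\subsection{Definition and first properties}

For a Lie group $F$ with finitely many components and maximal compact subgroup $K_F$, put $\nc(F)=\dim F/K_F$. This is additive in extensions. If $F'<F$ is closed with finitely many components, then $\nc(F')\leq\nc(F)$, with equality only if $F'$ is transitive on $F/K_F$. A discrete solvable subgroup $\Delta$ of an algebraic group $F$ is polycyclic \cite[Ch III]{Rag}. Its Hirsch length $\hl(\Delta)$ is its virtual cohomological dimension, so $\hl(\Delta)\leq\nc(F)$.

\begin{definition}\label{def:adim}
Let $\Sigma<G$ be discrete, $H=\overline\Sigma$, $\Delta=\Sigma\cap\Rad(H)$, and $S=H/\Rad(H)$. The \textbf{algebraic dimension} of $\Sigma$ is
\[ \adim(\Sigma)=\hl(\Delta)+\nc(S). \]
\end{definition}

\begin{lemma}\label{lem:adim}
Let $\Sigma<G$ be discrete and torsion-free.
\begin{enumerate}
\item $\cd(\Sigma)\leq\adim(\Sigma)\leq\nc(\overline\Sigma)$.
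\item If $V$ is $\Sigma$--rational and $V\not\subset V_\Sigma$, then $\adim(N_\Sigma(V))<\adim(\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\pi\colon H\to S$ be the projection. By Lemma \ref{lem:rational}(2), $\pi(\Sigma)$ acts properly on the contractible manifold $S/K_S$, which has an invariant triangulation. The stabilizers in $\Sigma$ of the simplices are torsion-free finite extensions of $\Delta$, so they have cohomological dimension $\hl(\Delta)$. The equivariant spectral sequence \cite[Ch VII]{Brown} gives the first inequality in (1). The second follows from $\hl(\Delta)\leq\nc(\Rad H)$.

For (2), put $\Sigma'=N_\Sigma(V)$, $\Delta'=\Sigma'\cap\Rad(\overline{\Sigma'})$, and $F=\overline{\pi(\Sigma')}$. The group $\pi(\Delta')$ is discrete in $\Rad(F)$. Since $\pi$ has solvable kernel, $\overline{\Sigma'}$ and $F$ have locally isomorphic semisimple quotients. Therefore
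\[ \adim(\Sigma')\leq\hl(\Delta)+\nc(\Rad F)+\nc(F/\Rad F)=\hl(\Delta)+\nc(F). \]
The unipotent group $\pi(V)$ is nontrivial, and $\pi(\Sigma')$ normalizes its lattice $\pi(\Sigma\cap V)$. So $F$ preserves $\{\pm p\}$, where $p$ spans the top exterior power of $\Lie\pi(V)$. If $\nc(F)=\nc(S)$, then $S=K_SF$ and the orbit $Sp$ is compact. But $\pi(V)$ lies in the unipotent radical of a parabolic subgroup of $S$, so a one-parameter subgroup contracts $p$ to zero. Hence $\nc(F)<\nc(S)$.
\end{proof}

\subsection{Subgroups of codimension less than the rank}

The last assertion of the next lemma is essentially the theorem of Berndt--Olmos \cite{BO} that a proper totally geodesic submanifold of $X$ has codimension at least $r$.

\begin{lemma}\label{lem:codim}
Let $P=LU$ be a parabolic subgroup, possibly $G$ itself, with Levi subgroup $L$. Let $R<L$ be a reductive algebraic subgroup and $\mf w\subset\mf u$ an $R$--invariant subspace with $\nc(R)+\dim\mf w>n-r$. Then $\mf r$ contains an ideal $\mf r_0$ of $\mf l$ which acts trivially on $\mf u/\mf w$, and which is either simple and non-compact or a line in the split center of $\mf l$. In particular, $\nc(R)\leq n-r$ for every proper reductive algebraic subgroup $R<G$.
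\end{lemma}

\begin{proof}
By Mostow \cite{Mostow}, some Cartan involution $\theta$ preserves both $\mf l$ and $\mf r$. Let $\mf q$ be its $(-1)$--eigenspace, and let $\mf e$ be the Killing orthogonal complement of $\mf r$ in $\mf l$. Since $n=\dim(\mf l\cap\mf q)+\dim\mf u$, the hypothesis says that
\[ \dim(\mf e\cap\mf q)+\dim(\mf u/\mf w)<r. \]
Let $\mf b$ be maximal abelian in $\mf r\cap\mf q$. Its centralizer in $\mf l\cap\mf q$ has dimension at least $r$, so its centralizer in $\mf e\cap\mf q$ has dimension at least $r-\dim\mf b$. The nonzero weights of $\mf b$ on $\mf e$ come in pairs $\pm\lambda$ exchanged by $\theta$, and each pair contributes at least one further dimension to $\mf e\cap\mf q$. So the number of these pairs plus $\dim(\mf u/\mf w)$ is less than $\dim\mf b$. Hence some nonzero $b\in\mf b$ acts trivially on $\mf e\oplus\mf u/\mf w$.

The kernel of the action of $\mf r$ on this space is an ideal of $\mf r$ that commutes with $\mf e$, so it is an ideal of $\mf l$. If $b$ is central in $\mf l$, take $\mf r_0=\R b$. Otherwise $b$ has a nonzero component in some non-compact simple ideal of $\mf l$, and the kernel contains that ideal.
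\end{proof}

\begin{proposition}\label{prop:large}
Let $\Sigma<G$ be discrete and not Zariski dense, with $\adim(\Sigma)>n-r$. Then $\Sigma$ lies in a proper parabolic subgroup $P_0=L_0U_0$ with $U_0\subset V_\Sigma$. If $U_0$ is abelian, then $P_0$ is maximal, and $\Lie\overline\Sigma$ contains a non-compact simple ideal $\mf r_0$ of $\mf l_0$ acting trivially on $\mf v_\Sigma/\mf u_0$.
\end{proposition}

\begin{proof}
Put $H=\overline\Sigma$, $W=R_u(H)$, and $V=V_\Sigma$, and let $R$ be a Levi subgroup of $H$. By Borel--Tits \cite{BT}, there is a parabolic subgroup $P=LU$ with $H\subset P$ and $W\subset U$. We may take $R\subset L$.

Let $\Delta=\Sigma\cap\Rad(H)$ and $W'=\overline\Delta\cap W$. Then $W'$ is normal in $H$ and contains $V$. The group $\overline\Delta/W'$ embeds in the torus $\Rad(H)/W$, so $\adim(\Sigma)\leq\nc(R)+\dim W'$. Let $H^\circ$ be the Zariski identity component. Since $[H^\circ,\Rad H]\subset W$, we have $[\Sigma\cap H^\circ,\Delta]\subset V$. So $\mf r$ acts trivially on $\mf w'/\mf v$.

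Lemma \ref{lem:codim} now gives an ideal $\mf r_0\subset\mf r$ of $\mf l$ acting trivially on $\mf u/\mf w'$. By complete reducibility, $[\mf r_0,\mf u]\subset\mf v$. As $H\neq G$, the parabolic $P$ is proper.

Choose a maximal split subalgebra $\mf a\subset\mf l$ and simple roots for which $P$ is standard. Let $\Theta$ be the set of simple roots in $\mf u$ that do not vanish on $\mf r_0\cap\mf a$. It is nonempty because the Dynkin diagram is connected. Let $P_0=L_0U_0\supset P$ be the standard parabolic subgroup obtained by deleting $\Theta$ from the diagram.

The subalgebra generated by $[\mf r_0,\mf u]$ is normalized by $\mf l$ and by the centralizer of $\mf r_0$ in $\mf u$, so it is an ideal of $\mf p$. It contains the root spaces of $\Theta$, so it contains $\mf u_0$. Thus $U_0\subset V$. By the choice of $\Theta$, the algebra $\mf r_0$ is an ideal of $\mf l_0$ and acts trivially on $\mf u/\mf u_0$.

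If $U_0$ is abelian, then $\Theta$ is a single root. If $\mf r_0$ were central, it would act on $\mf u_0$ by nonzero scalars, and so with nonzero trace on $\mf v$. This is impossible, since $\Sigma$ preserves a lattice in $V$ and hence $H$ acts on $\mf v$ with determinant $\pm1$.
\end{proof}

\section{The thin part}\label{sec:thin}

Let $\Ga<G$ be discrete and torsion-free, and fix a $\Z\Ga$--module $\E$. If $\Sigma<\Ga$ acts on a complex $\mc L$, we write $H^*_\Sigma(\mc L)$ for the cohomology of the Borel construction with coefficients in $\E$. We put $\widehat H^*_\Sigma(\mc L)=H^*_\Sigma(C\mc L,\mc L)$, where $C\mc L$ is the cone on $\mc L$ and the cone on the empty set is a point. There is an exact sequence
\begin{equation}\label{eq:les}
H^{k-1}_\Sigma(\mc L)\longrightarrow\widehat H^k_\Sigma(\mc L)\longrightarrow H^k(\Sigma;\E).
\end{equation}
An equivariant map that is a homotopy equivalence induces isomorphisms on these groups. We also use the fact that comparable order preserving maps of posets are homotopic.

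\subsection{The complex of unipotent subgroups}

Let $V$ be a $\Sigma$--rational unipotent subgroup, possibly trivial, normalized by $\Sigma$. Let $\mc U(\Sigma,V)$ be the order complex of the poset of $\Sigma$--rational unipotent subgroups properly containing $V$. The following argument is modeled on the treatment of $p$--subgroups of finite groups by Quillen \cite{Quillen} and Bouc \cite{Bouc}.

\begin{lemma}\label{lem:poset}
With this notation:
\begin{enumerate}
\item $H^k_\Sigma(\mc U(\Sigma,V))=0$ if $k>\adim(N_\Sigma(V'))$ for every vertex $V'$.
\item $\widehat H^k_\Sigma(\mc U(\Sigma,V))=0$ if $k>\adim(\Sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove both statements, for all $\Sigma$, by descending induction on $\dim V$. Filter $\mc U(\Sigma,V)$ by the full subcomplexes on the vertices of dimension at least $m$. Passing from $m+1$ to $m$ attaches the cone on $\mc U'$ for each vertex $V'$ of dimension $m$, where $\mc U'$ is the order complex of the vertices properly containing $V'$. By excision, the relative cohomology of this step is the product of the groups $\widehat H^k_{N_\Sigma(V')}(\mc U')$ over the orbits of such $V'$.

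If $V''$ properly contains $V'$, then so does $V''\cap N_G(V')$, because $V''$ is nilpotent. This subgroup is rational by Lemma \ref{lem:rational}(1). So the inclusion $\mc U(N_\Sigma(V'),V')\subset\mc U'$ is a homotopy equivalence. Statement (2) for $V'$ now gives statement (1) for $V$.

For (2), suppose first that $V\neq V_\Sigma$. Then $V_\Sigma$ is a vertex, and the inclusions $V'\subset V'V_\Sigma\supset V_\Sigma$ show that $\mc U(\Sigma,V)$ is contractible. So $\widehat H^*_\Sigma$ vanishes. If $V=V_\Sigma$, then (1) and Lemma \ref{lem:adim}(2) give $H^{k-1}_\Sigma(\mc U(\Sigma,V))=0$ for $k>\adim(\Sigma)$. Now apply \eqref{eq:les} and Lemma \ref{lem:adim}(1).
\end{proof}

\subsection{Subspaces associated to tori}

Let $\theta_x$ be the Cartan involution at $x\in X$. For an algebraic torus $T<G$ of positive dimension, write $\mf t=\mf t_c\oplus\mf t_s$ for the compact and split parts of its Lie algebra, and put
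\[ Y_T=\{x\in X\,:\,\theta_x=1\text{ on }\mf t_c\text{ and }\theta_x=-1\text{ on }\mf t_s\}. \]
This set is nonempty by \cite{Mostow}. If $x,y\in Y_T$, then $\theta_y\theta_x$ centralizes $\mf t$, and hence so do the transvections along the geodesic from $x$ to $y$. It follows that $Y_T$ is a connected, totally geodesic orbit of the proper reductive group $Z_G(T)$. By Lemma \ref{lem:codim}, $\dim Y_T\leq n-r$.

Under the embedding $x\mapsto\theta_x$ of $X$ in $\operatorname{End}(\g)$, the set $Y_T$ is the intersection of $X$ with an affine subspace. Its stabilizer in $G$ is therefore the stabilizer of its affine span, which is algebraic. So Lemma \ref{lem:adim}(1) gives
\begin{equation}\label{eq:Y}
\adim(\Sigma)\leq\dim Y_T\quad\text{whenever $\Sigma<\Ga$ preserves }Y_T.
\end{equation}

\subsection{Proof of Theorem \ref{thm:thin}}

\begin{proof}
Let $\mc K$ be the following $\Ga$--complex. Its vertices are the nontrivial $\Ga$--rational unipotent subgroups and the subspaces $Y_T$. A simplex consists of a chain of subgroups and a chain of subspaces, one of which may be empty, such that each of the subgroups preserves each of the subspaces.

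We claim that $H^k_\Ga(\mc K)=0$ for $k>n-r$. Let $\mc K_q$ consist of the simplices with at most $q$ subspaces. Then $\mc K_0=\mc U(\Ga,1)$, and the claim holds for $\mc K_0$ by Lemma \ref{lem:poset}(1) and the hypothesis. Let $\tau=(Y_1\supsetneq\dots\supsetneq Y_q)$ be a chain with stabilizer $\Ga_\tau$. The subgroups that can be added to $\tau$ are the vertices of $\mc U(\Ga_\tau,1)$. By excision,
\[ H^k_\Ga(\mc K_q,\mc K_{q-1})\cong\prod_{\tau}\widehat H^{k-q+1}_{\Ga_\tau}(\mc U(\Ga_\tau,1)), \]
where $\tau$ runs over representatives of the orbits of such chains. By \eqref{eq:Y},
\[ \adim(\Ga_\tau)\leq\dim Y_q\leq n-r-(q-1). \]
So these groups vanish for $k>n-r$ by Lemma \ref{lem:poset}(2). The filtration is finite, and the claim follows.

By the Margulis lemma, if $\eps$ is small then the elements of $\Ga$ moving a given point less than $2\eps$ generate a virtually nilpotent group. The preimage $X_\eps$ of $M_\eps$ has the locally finite open cover by the sets $\{x:d(x,\ga x)<2\eps\}$, $\ga\neq1$. Normalizing the functions $\max(0,2\eps-d(x,\ga x))$ gives an equivariant map from $X_\eps$ to the nerve of this cover. We now map the nerve to $\mc K$.

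For $\ga\neq1$, let $B_\ga$ be the Zariski identity component of $\overline{\langle\ga\rangle}$, and let $T_\ga$ be its maximal torus. The group $B_\ga$ is nontrivial because $\ga$ has infinite order. Write a simplex of the nerve as $\omega=\omega_u\sqcup\omega_s$, where $\omega_u$ consists of those $\ga$ with $T_\ga$ trivial. The groups $B_\ga$, $\ga\in\omega$, lie in one Zariski connected nilpotent group, which is the direct product of a torus and a unipotent group.

To a nonempty face of $\omega_u$ assign the group generated by its $B_\ga$, which is unipotent and $\Ga$--rational. To a nonempty face of $\omega_s$ assign $Y_T$, where $T$ is generated by its $T_\ga$. These unipotent groups centralize these tori, so they preserve the subspaces. We obtain a simplicial map to $\mc K$ from the join of the barycentric subdivisions of $\omega_u$ and $\omega_s$. These maps are compatible with faces and with the action of $\Ga$.

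Thus there is an equivariant map $X_\eps\to\mc K$, and the restriction factors as
\[ H^k(\Ga;\E)\longrightarrow H^k_\Ga(\mc K)\longrightarrow H^k_\Ga(X_\eps)=H^k(M_\eps;\E). \]
It is zero for $k>n-r$ by the claim.
\end{proof}

\section{Arithmeticity}\label{sec:arith}

Until \S\ref{sec:final}, the group $\Ga$ is discrete and Zariski dense, and rational means $\Ga$--rational. A nonzero nilpotent $z\in\g$ is rational if $\exp(\R z)$ is. We write $B$ for the Killing form.

The Lie algebra $\mf u$ of a horospherical subgroup is the positive part of a grading $\g=\bigoplus_{|i|\leq s}\g^{(i)}$ by the eigenvalues of a split element $h_0$. We use the standard fact that the centralizer of $\mf u$ in $\g$ is the top piece $\g^{(s)}$. By the graded Jacobson--Morozov theorem, any nonzero $z\in\g^{(s)}$ lies in an $\mf{sl}_2$--triple $(z,h,f)$ with $h\in\g^{(0)}$ and $f\in\g^{(-s)}$.

\subsection{Elements of height two}

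Let $z\neq0$ satisfy $\ad(z)^3=0$. An $\mf{sl}_2$--triple $(z,h,f)$ gives a grading $\g=\g_{-2}\oplus\dots\oplus\g_2$ by the eigenvalues of $\ad h$. The parabolic subgroup $P_z$ with Lie algebra $\g_0+\g_1+\g_2$, its unipotent radical $U_z$, and the subspace
\[ J_z=\g_2=\ad(z)^2\g \]
depend only on $\R z$. The centralizer of $z$ in $\g$ is the sum of $\mf u_z$ and the centralizer of the triple. Let $w\in G$ be the Weyl element of the triple. It reverses the grading, so $U_z$ is reflexive.

If $z$ is rational, let $H_z\subset P_z$ be the Zariski closure of $N_\Ga(\R z)$ and put $V_z=V_{N_\Ga(\R z)}$. The next lemma is where Zariski density enters.

\begin{lemma}\label{lem:generic}
Let $z$ be rational with $\ad(z)^3=0$, and let $V$ be a rational unipotent subgroup. Let $\mf x\subset\g_0$ be a subspace that centralizes $J_z$ and satisfies $\Ad(U_z)\mf x\subset\mf v$. Then the ideal $\mf s$ of $\g_0$ generated by $\mf x$ is semisimple and is contained in $\Lie H_z$.
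\end{lemma}

\begin{proof}
The elements of $\mf x$ are nilpotent, so $\mf s$ is semisimple. Let $L$ be the centralizer of $h$ in $G$, and let $\mf c$ be the centralizer of $J_z$ in $\g_0$. Then $\mf c$ is $L$--invariant. It commutes with $z$ and $h$, hence with $f$, so $w$ fixes it pointwise.

Each $g$ in the Zariski open cell $U_zwP_z$ can be written as $g=uw\ell u'$ with $u,u'\in U_z$ and $\ell\in L$ depending algebraically on $g$. Since $\mf x\subset\Ad(u')\mf v$, we have
\[ \Ad(g)\mf v\supset\Ad(uw\ell)\mf x=\Ad(u\ell)\mf x, \]
and the right side centralizes $z$. If $g\in\Ga$, then $gVg^{-1}\cap N_G(\R z)$ is rational by Lemma \ref{lem:rational}(1), so it lies in $H_z$. Hence $\Ad(u\ell)\mf x\subset\Lie H_z$. This is a Zariski closed condition on $g$, so it holds for all $u$ and $\ell$. Taking $u=1$ proves the lemma.
\end{proof}

We call a pair $(z,V)$ \textbf{admissible} if $z$ and $V$ are rational, $\ad(z)^3=0$, and $U_z\subset V\subset Z_G(z)$. In that case $\mf v=\mf v_0\oplus\g_1\oplus J_z$, where $\mf v_0=\mf v\cap\g_0$ centralizes the triple.

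\begin{lemma}\label{lem:admissible}
Let $V$ be rational and contain a horospherical subgroup $U$ that is non-abelian or reflexive. Let $z$ be a rational element of the center of $\mf v$. Then $z$ belongs to an admissible pair, and $J_z$ lies in the center of $\mf u$.
\end{lemma}

\begin{proof}
We have $z\in\g^{(s)}$, so $\ad(z)^3=0$ and $J_z\subset\g^{(s)}$. Choose the triple so that $h$ commutes with $h_0$. Since $\mf u$ centralizes $z$, it lies in $\mf p_z$. So no root is positive on $h_0$ and negative on $h$, and we may choose simple roots for which both are dominant. In particular, $U_z$ normalizes $U$. Put $\mf x=\mf u\cap\g_0$.

Suppose $\mf x=0$, so that $U\subset U_z$. We claim that $U=U_z$, so that $(z,V)$ is admissible. Otherwise at least two simple roots are nonzero on $h$. The highest root takes the value $2$ on $h$. So there are exactly two, $\alpha$ and $\beta$, each has coefficient one in the highest root, and $h=h_\alpha+h_\beta$ is the sum of the corresponding fundamental coweights. We may assume that $U$ is the horospherical subgroup defined by $h_\alpha$, and then $U$ is abelian. The element $h_\alpha-h_\beta$ centralizes $\g_{\pm2}$, so it is fixed by $w$. As $wh=-h$, we get $wh_\alpha=-h_\beta$. So the opposite of $U$ is conjugate to the horospherical subgroup defined by $h_\beta$, and $U$ is not reflexive. This contradiction proves the claim.

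Suppose $\mf x\neq0$. By Lemma \ref{lem:generic}, $\Lie H_z$ contains the semisimple ideal $\mf s$ of $\g_0$ generated by $\mf x$. We have $V\subset H_z$ and $H_z\cap U_z\subset R_u(H_z)$. So $V\cap U_z\subset V_z$ by Lemma \ref{lem:rational}(3). Hence $\mf v_z$ contains $J_z$ and $[\mf x,\g_1]$. It is normalized by $\mf s$, so it contains $[\mf s,\g_1]$. We show that $[\mf s,\g_1]=\g_1$, which makes $(z,V_z)$ admissible.

The algebra $\mf s$ centralizes $\g_2$ and its dual $\g_{-2}$, so
\[ [\mf s,\g]=\mf s\oplus[\mf s,\g_1]\oplus[\mf s,\g_{-1}]. \]
This space is normalized by the centralizer of $\mf s$, so the subalgebra it generates is an ideal, and is all of $\g$. Let $y\in\g_1$ commute with $\mf s$. Then $\ad y$ preserves $[\mf s,\g]$. By degree, it maps $[\mf s,\g]$ into $\mf s$. Its image is Killing orthogonal to $\mf s$, so it vanishes on $[\mf s,\g]$. Thus $y$ is central in $\g$, and $y=0$.
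\end{proof}

\subsection{Proof of Theorem \ref{thm:arith}}

We will decrease $J_z$ until $V$ centralizes it. For this we need the following lemma, which is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:jordan}
Let $(z,h,f)$ be an $\mf{sl}_2$--triple with $\ad(z)^3=0$ in a complex simple Lie algebra $\g$. Let $\mf v_0$ be a set of elements centralizing the triple, and let $y\in\g_1$ be nonzero. If $\mf v_0$ centralizes $[y,\g_1]$, then $[y,\g_1]$ properly contains $[\mf v_0,\g_2]$.
\end{lemma}

\begin{lemma}\label{lem:descent}
If $(z,V)$ is admissible and $V$ does not centralize $J_z$, then there is an admissible pair $(z',V')$ with $J_{z'}\subsetneq J_z$.
\end{lemma}

\begin{proof}
Write $J=J_z$ and $I=[\mf v_0,J]\neq0$. The center $\mf z$ of $\mf v$ lies in $J$. We first find a nonzero rational subspace of $I\cap\mf z$. The second center $\mf z_2=\{y\in\mf v:[y,\mf v]\subset\mf z\}$ is rational. It is graded by $\ad h$, say $\mf z_2=\mf y_0\oplus\mf y_1\oplus\mf y_2$. Since $\mf z$ has degree two, $\mf y_0$ centralizes $\mf v_0+\g_1$.

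If $\mf y_1=0$, then $[\mf v,\mf z_2]=[\mf v_0,\mf y_2]+[J,\mf y_0]\subset I\cap\mf z$. This subspace is rational, and it is nonzero because $\mf v$ is not abelian.

Suppose $\mf y_1\neq0$. The algebra $\g_\C$ is simple or is the sum of two conjugate simple ideals. We denote components in these ideals by a superscript $i$. The spaces $I^i=[\mf v_0,J^i]$ have a common dimension $e$. If $y\in(\mf y_1)_\C$ has $y^i\neq0$, then $[y,\g_1^i]\subset\mf z_\C$, so by Lemma \ref{lem:jordan} this space properly contains $I^i$. It follows that $I\subset\mf z$, and so $J\subset\mf z_2$. It also follows that the set
\[ \mc W=\{y\in(\mf z_2)_\C\,:\,\dim[y,\mf v_\C]\leq e\} \]
lies in $(\mf y_0+J)_\C$. It contains each $J^i$. Hence $[\mc W,\mf v_\C]$ spans $I_\C$. But $\mc W$ is invariant under the action of $\Aut(\C)$ on $\mf v_\C=\mf v_\Q\otimes\C$. So $I$ itself is rational.

In either case we obtain a rational $z'\in I\cap\mf z$. By Lemma \ref{lem:admissible} applied to $U_z$, it belongs to an admissible pair and $J_{z'}\subset J$. Suppose $J_{z'}=J$. Then $\ad(z')^2\colon\g_{-2}\to J$ is bijective. Complete $z'$ to a triple $(z',h',f')$ with $f'\in\g_{-2}$. Since $\ad(z')^2f'=-2z'$ and $\mf v_0$ centralizes $z'$, it also centralizes $f'$. Hence $B(f',I)=0$. This contradicts $B(f',z')=\frac12B(h',h')>0$.
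\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:arith}]
By Lemma \ref{lem:admissible}, admissible pairs exist. Choose one, $(z,V)$, with $\dim J_z$ minimal. By Lemma \ref{lem:descent}, $V$ centralizes $J_z$. Lemma \ref{lem:generic} with $\mf x=\mf v_0$ shows that $\mf v_0$ lies in a semisimple subalgebra of $\Lie H_z$. Hence $\mf v_0\cap\Lie R_u(H_z)=0$. On the other hand, $U_z\subset R_u(H_z)$. Therefore $V\cap R_u(H_z)=U_z$, and $U_z$ is rational by Lemma \ref{lem:rational}(3). Theorem \ref{thm:BM} completes the proof.
\end{proof}

\subsection{Subgroups of large algebraic dimension}

\begin{proposition}\label{prop:lattice}
If $\Ga$ has a subgroup $\Sigma$ that is not Zariski dense and has $\adim(\Sigma)>n-r$, then $\Ga$ is a lattice.
\end{proposition}

\begin{proof}
Let $P_0=L_0U_0$ be given by Proposition \ref{prop:large}. By Theorem \ref{thm:arith}, we may assume that $U_0$ is abelian, so we also have the simple ideal $\mf r_0$ of $\mf l_0$. Let $V\subset V_\Sigma$ be the smallest rational unipotent subgroup containing $U_0$. It exists by Lemma \ref{lem:rational}(1), and it is normalized by $\Ga\cap P_0$. By Theorem \ref{thm:BM}, it suffices to show that $V$ is horospherical. Assume $V\neq U_0$.

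\emph{Step 1: Reduction to $\mf{sl}_m$.} The nonzero algebra $\mf v\cap\mf l_0$ consists of nilpotent elements and commutes with $\mf r_0$. So $\mf l_0$ has a second non-compact simple ideal. Thus the simple root defining $P_0$ has coefficient one in the highest root and is not an end vertex of the Dynkin diagram. This happens only in type $\mathrm A_r$ with $r\geq3$. Hence $\g=\mf{sl}_m(\K)$ with $\K=\R$, $\C$ or $\mathbb H$.

The group $P_0$ is the stabilizer of a subspace $E\subset\K^m$, and $\mf u_0=\Hom(F,E)$ where $F=\K^m/E$. After applying an automorphism of $\g$, we may assume that $\mf r_0=\mf{sl}(E)$ and that $\mf v_0=\mf v/\mf u_0$ lies in $\mf{sl}(F)$. Put
\[ F_1=\mf v_0F,\qquad F_2=F/F_1,\qquad k=\dim_\K E,\qquad l=\dim_\K F_2. \]
The center of $\mf v$ is $\mf z=\Hom(F_2,E)$. Its normalizer $P_1\subset P_0$ is the stabilizer of the flag $E\subset\widetilde F_1$, where $\widetilde F_1\subset\K^m$ is the preimage of $F_1$. Let $H_1$ be the Zariski closure of $\Ga\cap P_1$. It contains $\overline\Sigma$ and normalizes $V$.

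\emph{Step 2: Galois conjugates.} The Zariski closure of the image of $H_1$ in $\mathrm{GL}(\mf v)$ is defined over $\Q$. Choose a maximal semisimple subalgebra $\mf m$ of its Lie algebra that is defined over $\Q$. After conjugating $L_0$ by an element of $H_1$, we may assume that $\mf m$ contains $\mf r_0$. Since $\mf r_0+\mf u_0$ is an ideal of $\mf p_1$, the algebra $\mf r_0$ is an ideal of $\mf m$.

The group $\Aut(\C)$ permutes the simple ideals of $\mf m_\C$. Let $\mc O$ be the orbit containing those of $(\mf r_0)_\C$, and put $A_{\mf s}=[\mf s,\mf v_\C]$ for $\mf s\in\mc O$. If $\mf s\subset(\mf r_0)_\C$, then $A_{\mf s}$ is the intersection of $(\mf u_0)_\C$ with a simple ideal of $\g_\C$. It follows that every $A_{\mf s}$ is an abelian ideal of $\mf v_\C$, and that the numbers $\dim A_{\mf s}$ and $\dim(A_{\mf s}\cap\mf z_\C)>0$ do not depend on $\mf s$. The sum of the $A_{\mf s}$ is a subalgebra defined over $\Q$ that contains $\mf u_0$, so it is $\mf v_\C$.

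As $V\neq U_0$, some $\mf s\in\mc O$ is not contained in $(\mf r_0)_\C$. It commutes with $\mf r_0$ and acts nontrivially on $\mf z_\C$, so it embeds in $\mf{sl}(F_2)_\C$. It is isomorphic to a simple ideal of $\mf{sl}(E)_\C$. Hence $l\geq k$.

\emph{Step 3: We have $l=k$.} Suppose $l>k$. For $g$ in a Zariski open subset of $G$, the subspace $E'=gE$ meets $\widetilde F_1$ trivially. Then $\Ad(g)\mf u_0\cap\mf p_1$ contains every endomorphism with image in $E'$ that kills $E'+\widetilde F_1$. These act trivially on $E$. On $F_2$ they induce the nilradical of the stabilizer of the image of $E'$, which is a proper nonzero subspace.

If $g\in\Ga$, these endomorphisms lie in $\Lie H_1$, because $gVg^{-1}\cap P_1$ is rational by Lemma \ref{lem:rational}(1). By Zariski density, the image of $\Lie H_1$ in $\mf{gl}(\mf z)$ contains all such nilradicals, and so contains $\mf{sl}(F_2)$. Thus $\mf m$ maps onto $\mf{sl}(E)\oplus\mf{sl}(F_2)$. The ideal $\mf s$ of Step 2 is then isomorphic to a simple ideal of $\mf{sl}(F_2)_\C$, which contradicts $l>k$.

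\emph{Step 4: $V$ is horospherical.} As a module for $\mf{sl}(E)\oplus\mf{sl}(F_2)$, the space $\mf z_\C$ is irreducible if $\K\neq\C$, and is the sum of two conjugate irreducible modules if $\K=\C$. Since $l=k$ and $\dim(A_{\mf s}\cap\mf z_\C)$ is constant, each member of $\mc O$ maps onto a single simple ideal of $(\mf{sl}(E)\oplus\mf{sl}(F_2))_\C$. As $\mc O$ is closed under complex conjugation, it corresponds bijectively to the set of these ideals. So each irreducible summand of $\mf z_\C$ lies in exactly two of the $A_{\mf s}$ and meets the others trivially.

The intersection of three distinct $A_{\mf s}$ is therefore an ideal of $\mf v_\C$ that misses the center, and is zero. It follows that $A_{\mf s}\cap A_{\mf s'}$ is central for $\mf s\neq\mf s'$. Consequently $[\mf v,\mf v]\subset\mf z$, and $\mf v_\C/\mf z_\C$ is the direct sum of the images of the $A_{\mf s}$. These images have equal dimension, and half of them make up $(\mf u_0/\mf z)_\C$. Hence
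\[ \dim\mf v_0=\dim(\mf u_0/\mf z)=\dim\Hom(F_1,E)=\dim\Hom(F_2,F_1). \]
The inclusion $[\mf v_0,\mf u_0]\subset\mf z$ says that $\mf v_0$ kills $F_1$, that is, $\mf v_0\subset\Hom(F_2,F_1)$. So equality holds, and $V$ is the unipotent radical of $P_1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main} and its corollaries}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Ga$ is not Zariski dense, then $\adim(\Ga)>n-r$ by Lemma \ref{lem:adim}(1), and Proposition \ref{prop:large} gives conclusion (2).

Suppose $\Ga$ is Zariski dense and is not a lattice. The normalizer of a nontrivial unipotent subgroup is not Zariski dense. So by Proposition \ref{prop:lattice}, the hypothesis of Theorem \ref{thm:thin} holds. For $k>n-r$ and small $\eps$, the restriction $H^k(M;\E)\to H^k(M_\eps;\E)$ is then zero, and it is injective by Theorem \ref{thm:thick}. Hence $H^k(\Ga;\E)=0$ for all $\E$ and all $k>n-r$, contradicting $\cd(\Ga)>n-r$.
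\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conj}]
If $r=1$, then $\hd(\Ga)\geq n$ forces $M$ to be compact. If $r\geq2$, then $\Ga$ maps isomorphically onto a discrete, Zariski dense subgroup of the adjoint group. This subgroup lies in no proper parabolic subgroup, so it is a lattice by Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:nounip}]
Non-cocompact lattices contain nontrivial unipotent elements by the Kazhdan--Margulis theorem \cite[Ch XI]{Rag}. So do the groups in case (2) of Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
A proper parabolic subgroup fixes a point of $\partial_\infty X$, so $\cd(\Ga)\leq n-r$. Since $n-r\geq3$, the first assertion follows from the Eilenberg--Ganea theorem \cite[Ch VIII, Thm 7.1]{Brown}. By Poincar\'e duality, $H^j_c(M;\E)\cong H_{n-j}(\Ga;\E)=0$ for $j<r$. Finally, a connected non-compact manifold with $H^1_c(M;\Z)=0$ has one end.
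\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:jordan}}\label{app}

We use the well-known Jordan algebra structure on $J=\g_2$ and its action on $\g_1$, and we derive the identities we need. For $j,k\in J$ and $v\in\g_1$, put
\[ j^-=[f,[f,j]],\qquad j\circ k=[[j,f],k],\qquad T_jv=[j,[f,v]]=[[j,f],v]. \]
The maps $j\mapsto j^-$ and $v\mapsto[f,v]$ are isomorphisms onto $\g_{-2}$ and $\g_{-1}$, and $T_z$ is the identity. Since $[j,v]=0$ and $[f,[f,v]]=0$, the Jacobi identity gives
\begin{equation}\label{eq:A1}
[[j,f],[f,v]]=-[f,T_jv],\qquad [j^-,v]=-2[f,T_jv].
\end{equation}
Applying $\ad[j,f]$ to $T_kv=[k,[f,v]]$ and using the first identity, we get
\begin{equation}\label{eq:A2}
T_jT_k+T_kT_j=T_{j\circ k}.
\end{equation}
The symmetric form $\langle j,k\rangle=B(j^-,k)$ on $J$ is nondegenerate. By the second identity in \eqref{eq:A1}, the orthogonal complement of $[y,\g_1]$ is
\[ [y,\g_1]^\perp=\{a\in J\,:\,T_ay=0\}. \]

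Fix $x\in\mf v_0$. It acts on $J$ by a derivation of $\circ$ that is skew for this form. As it centralizes $[y,\g_1]$, we have $T_{[x,j]}y=0$ for all $j\in J$. Let $a\in[y,\g_1]^\perp$ and put $b=[x,a]$. We claim that $b=0$.

Since $[x,a\circ j]=b\circ j+a\circ[x,j]$, equation \eqref{eq:A2} gives
\[ 0=T_{[x,a\circ j]}y=\big(T_bT_j+T_jT_b+T_aT_{[x,j]}+T_{[x,j]}T_a\big)y=T_bT_jy \]
for all $j\in J$. By \eqref{eq:A1}, this says that $[b,[\g_{-2},y]]=0$. As $[b,y]=0$, the element $y$ commutes with $[b,\g_{-2}]$. For $\xi\in\g_{-1}$ and $\eta\in\g_{-2}$ we have
\[ B([[b,\xi],y],\eta)=-B(\xi,[b,[y,\eta]])=0, \]
so $y$ commutes with $[b,\g_{-1}]$. It commutes with $[b,\g_i]$ for $i\geq0$ by degree. Hence $y$ centralizes $[b,\g]$.

If $b\neq0$, complete it to a triple $(b,h_b,f_b)$. Then $[b,\g]$ contains $h_b$ and the sum $\mf n$ of the positive eigenspaces of $\ad h_b$. Since $\mf n$ is the nilradical of a proper parabolic subalgebra, its centralizer lies in $\mf n$, where $\ad h_b$ is injective. This forces $y=0$, a contradiction. So $b=0$.

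We have shown that $[y,\g_1]^\perp$ is centralized by $\mf v_0$, and so is orthogonal to $[\mf v_0,J]$. Therefore $[\mf v_0,J]\subset[y,\g_1]$. The inclusion is proper, because $z$ is orthogonal to $[\mf v_0,J]$ while $T_zy=y\neq0$. \qed

\end{document}
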